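# Beyond the logarithm for geodesic periods of eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge, Xi and Zhang proved that geodesic periods of eigenfunctions on a negatively curved surface are $O((\log\lambda)^{-1/2})$. We prove that for almost every $C^q$ metric, $q\ge5$, on any closed surface, they are $O(\lambda^{-\delta_q})$, uniformly over all eigenfunctions and all geodesics. For almost every $C^\infty$ metric we obtain any prescribed subpolynomial rate. Sup norms gain the same factor. For individual nonpositively curved surfaces, we prove the logarithmic bound under a weaker curvature hypothesis than was known, with an exponent that is optimal for quasimodes.

## 1. Introduction

Let $M$ be a closed connected surface with metric $g$. Throughout, $\gamma$ is a unit-speed geodesic, $b\in C_c^\infty((-\frac12,\frac12))$, and $-\Delta_ge_\lambda=\lambda^2e_\lambda$ with $\|e_\lambda\|=1$. Unmarked norms of functions are $L^2$ norms.

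### Known results

Geodesic periods are $O(1)$, by Good, Hejhal and Zelditch (see [Z]). They are $o(1)$ if the curvature $K$ is negative, by Chen and Sogge [CS]. Sogge, Xi and Zhang [SXZ] proved
$$\int b(s)e_\lambda(\gamma(s))\,ds=O\big((\log\lambda)^{-1/2}\big)\tag{1.1}$$
if $\int_{B_r}K\le-\delta r^N$ for all balls of radius $r\le1$. Wyman [Wy] treated other curves.

The best result I know is that of Canzani and Galkowski [CG1, Theorem 3]. They prove (1.1) for all curves on Anosov surfaces, and for geodesics under the case $p=\frac12$ of the following condition.

> $(H_p)$ We have $K\le0$, and there are $L,C_0>0$ such that $\int_{N_r(\sigma)}|K|\,dV\ge\exp(-C_0r^{-p})$ for $0<r\le1$ and every geodesic segment $\sigma$ of length $L$ in the universal cover. Here $N_r$ denotes the $r$-neighbourhood.

The hypothesis of [SXZ] implies $(H_p)$ for every $p>0$. Like Bérard's sup-norm bound [B], all these results gain only $(\log\lambda)^{-1/2}$, because they follow waves for time $c\log\lambda$.

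To my knowledge, no better rate was known for typical metrics either. Kaloshin, Wyman and Xi [KWX] obtain little-$o$ improvements for Baire generic metrics, and [CG2] obtains a logarithmic gain in the Weyl law for typical metrics. Power savings for sup norms are known in other settings: for Hecke eigenfunctions [IS], for frequency-dependent random pseudodifferential perturbations of the Laplacian [IV], and in the degree of a random cover [KT].

### New results

We allow quasimodes. For $u\in H^2(M)$ put
$$\|u\|_{\lambda,\eta}=\|u\|+(\lambda\eta)^{-1}\|(\Delta_g+\lambda^2)u\|,$$
so that $\|e_\lambda\|_{\lambda,\eta}=1$.

Fix any smooth metric $g_0$. For $k\ge1$ take a maximal $2^{-k}$-separated set $\{x_{kj}\}_j$ and a smooth partition of unity $\psi_{kj}\ge0$ with
$$\operatorname{supp}\psi_{kj}\subset B_{g_0}(x_{kj},2^{1-k}),\qquad \|\psi_{kj}\|_{C^l}\le C_l2^{kl}.$$
For each $k$ there are $O(4^k)$ supports, and they have bounded overlap. Given a nonincreasing sequence $0<a_k\le2^{-6k}$ and independent standard Gaussians $\xi_{kj}$, set
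$$\phi=\sum_ka_k\sum_j\xi_{kj}\psi_{kj}.$$
Almost surely $\max_j|\xi_{kj}|=O(k)$. Hence $\phi\in C^l$ whenever $\sum_k ka_k2^{kl}<\infty$, and in particular $\phi\in C^5$. For large $\lambda$ define
$$m(\lambda)=\max\{2^k:2^k\le\lambda a_k\},\qquad \eta(\lambda)=m(\lambda)^{-1/8}.$$
Then $m$ is nondecreasing, $m(2\lambda)\le2m(\lambda)$, and
$$m(\lambda)^7\le\lambda.\tag{1.2}$$

**Theorem 1.** *Suppose $m(\lambda)\ge(\log\lambda)^{10}$ for large $\lambda$, and let $f\in C^5(M)$ be real. Almost surely, the metric $g=e^{2(f+\phi)}g_0$ has the following property. There is $C$ such that for all large $\lambda$, all $u\in H^2(M)$, all geodesics $\gamma$ of $g$ and all $b$, with $\eta=\eta(\lambda)$,*
$$\Big|\int b(s)u(\gamma(s))\,ds\Big|\le C\|b\|_{C^4}\,\eta^{1/2}\|u\|_{\lambda,\eta},\qquad \|u\|_\infty\le C(\lambda\eta)^{1/2}\|u\|_{\lambda,\eta}.$$

**Corollary 2.**

*(a) Let $q\ge5$ be an integer, $f\in C^q$, $a_k=2^{-(q+1)k}$ and $\delta=\frac1{16(q+2)}$. Almost surely $g$ is $C^q$ and, uniformly in $\gamma$,*
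$$\int b(s)e_\lambda(\gamma(s))\,ds=O(\lambda^{-\delta}),\qquad \|e_\lambda\|_\infty=O(\lambda^{1/2-\delta}).$$
*For every closed geodesic, $|\int_\gamma e_\lambda\,ds|\le C_g|\gamma|\lambda^{-\delta}$.*

*(b) Let $\varepsilon(\lambda)\to0$ arbitrarily slowly. There is a choice of $(a_k)$ such that, for each $f\in C^\infty$, almost surely $g$ is $C^\infty$ and these bounds hold with $\varepsilon(\lambda)$ in place of $\delta$.*

*The metrics satisfying (a) are $C^q$-dense, and those satisfying (b) are $C^\infty$-dense, among all metrics. In particular they are dense among negatively curved metrics.*

Since $f$ is arbitrary, "almost every" holds in the sense of prevalence [HSY] in each smooth conformal class. As an example, (b) gives the rate $\exp(-\log\lambda/\log\log\lambda)$, which beats every power of $\log\lambda$. No curvature assumption is made, and the metric does not depend on $\lambda$.

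The second theorem involves no randomness. It contains the main theorem of [SXZ] and extends the range $p\le\frac12$ of [CG1] to $p<1$.

**Theorem 3.** *Let $g$ be smooth and satisfy $(H_p)$. For every $\epsilon>0$ and large $\lambda$, uniformly in $\gamma$,*
$$\Big|\int b(s)u(\gamma(s))\,ds\Big|\le C_{g,b,\epsilon}\Big((\log\lambda)^{-1/2}+(\log\lambda)^{-\frac1{2p}+\epsilon}\Big)\|u\|_{\lambda,1/\log\lambda}.$$
*In particular, (1.1) holds whenever $p<1$. For each $p>1$ there is a surface satisfying $(H_p)$ on which the exponent $\frac1{2p}$ in this quasimode estimate cannot be increased.*

We do not beat the logarithm for a prescribed metric, such as a hyperbolic one. We also do not obtain a fixed power for $C^\infty$ metrics, and at $p=1$ Theorem 3 loses an $\epsilon$.

### Method

The proof of Theorem 1 follows waves only for a fixed short time. A small part of the randomness gives random phases to $m$ thin beams leaving the geodesic. The resolvent is holomorphic in each phase in a half-plane, so each beam's contribution has almost zero mean, whatever happens to the beam later. This is a form of spectral averaging [We, CH].

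We upgrade this to an estimate with overwhelming probability by Stein's method, as used for concentration in [Ch, NV]. The only further input is an $\ell^1$ gradient bound, which the resolvent identity supplies.

Theorem 3 combines the Gauss–Bonnet argument of [SXZ], averaging along normal tubes in the spirit of [CG1], and a count of almost flat quadrilaterals.

## 2. Outgoing waves

Let the metric be $C^5$. Let $\Sigma$ be a geodesic segment (codimension $d=1$) or a point $x$ (codimension $d=2$). In a Fermi or normal chart about $\Sigma$, write points as $(z,\rho)$, where $z$ is a unit normal to $\Sigma$ and $\rho\ge0$ is arclength along the normal geodesic. Thus $z=(s,\pm)$ if $d=1$, and $z\in S^1$ if $d=2$. We have $dV=\rho^{d-1}\Theta\,d\rho\,dz$, where $\Theta$ is $C^2$ across $\Sigma$ and equals $1$ on $\Sigma$.

Define
$$\Phi(\rho)=e^{i\lambda\rho},\qquad P_A(u)=\int_\Sigma Au\,ds\qquad(d=1),$$
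$$\Phi(\rho)=\lambda^{1/2}H_0^{(1)}(\lambda\rho),\qquad P_A(u)=2\lambda^{-1/2}A(x)u(x)\qquad(d=2).$$
By the standard asymptotics of the Hankel function,
$$|\Phi|\le C\rho^{-(d-1)/2},\qquad \Phi'=i\lambda\Phi+O_r(1)\ \text{ for }\rho\ge r>0.\tag{2.1}$$

**Lemma 4.** *Let $A\in C_c^2$ be supported in the chart, with $\partial_\rho A=0$ near $\Sigma$. Put $w=\Theta^{-1/2}A\Phi$. For $u\in H^2$,*
$$\frac1{2i\lambda}\int w\,(\Delta+\lambda^2)u=P_A(u)+\int\Big(\frac{\Phi'}{i\lambda}\Theta^{-1/2}\partial_\rho A+\frac{\Phi}{2i\lambda}\Delta(\Theta^{-1/2}A)\Big)u.\tag{2.2}$$

*Proof.* Off $\Sigma$ we have $(\Delta+\lambda^2)\Phi=\Phi'\partial_\rho\log\Theta$. Hence
$$(\Delta+\lambda^2)w=2\Phi'\Theta^{-1/2}\partial_\rho A+\Phi\Delta(\Theta^{-1/2}A).$$
For smooth $u$, apply Green's formula on $\{\rho>t\}$ and let $t\to0$. The boundary term tends to $2i\lambda P_A(u)$. For $d=1$ this follows from $\Phi'(0)=i\lambda$ on each side. For $d=2$ it follows from $\rho\Phi'\to2i\lambda^{1/2}/\pi$ and $\rho\Phi\to0$. The general case follows by density, since $H^2\subset C^0$. ∎

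## 3. A concentration lemma

Let $\zeta$ be a standard Gaussian vector in $\mathbb R^I$, with $I$ finite. Let $d_1,\dots,d_m$ be unit vectors, not necessarily orthogonal. Write $\mathbb E_n$ for averaging over the component of $\zeta$ along $d_n$.

**Lemma 5.** *Let $X=\sum_{n=1}^mX_n$, where the $X_n:\mathbb R^I\to\mathbb C$ are $C^1$. Suppose that everywhere*
$$|X_n|\le\alpha,\qquad\sum_n|\partial_{d_n}X|\le\beta,\qquad\sum_n|\mathbb E_nX_n|\le1.$$
*Then $\mathbb P(|X|\ge3)\le4\exp(-1/(6\alpha\beta))$.*

*Proof.* By considering $\pm\operatorname{Re}X$ and $\pm\operatorname{Im}X$, it suffices to bound $\mathbb P(X\ge2)$ for real $X_n$. Write $\zeta=\zeta^\perp+td_n$ and put
$$Y_n(\zeta)=e^{t^2/2}\int_t^\infty(X_n-\mathbb E_nX_n)(\zeta^\perp+\tau d_n)\,e^{-\tau^2/2}\,d\tau.$$
The integral over all of $\mathbb R$ vanishes, so
$$|Y_n|\le2\alpha e^{t^2/2}\int_{|t|}^\infty e^{-\tau^2/2}d\tau\le3\alpha.$$
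Also $tY_n-\partial_tY_n=X_n-\mathbb E_nX_n$. For $\mu\ge0$, Gaussian integration by parts gives
$$\mathbb E[Xe^{\mu X}]=\sum_n\mathbb E\big[(\mathbb E_nX_n+\mu Y_n\partial_{d_n}X)e^{\mu X}\big]\le(1+3\alpha\beta\mu)\,\mathbb Ee^{\mu X}.$$
Integrating in $\mu$, we get $\mathbb Ee^{\mu X}\le\exp(\mu+\frac32\alpha\beta\mu^2)$. Now apply Markov's inequality with $\mu=1/(3\alpha\beta)$. ∎

## 4. One frequency and one geodesic

Fix $R$ and let $\mathcal G_R=\{e^{2h}g_0:\|h\|_{C^5}\le R\}$. In this section $B(x,r)$ denotes a $g_0$-ball, and constants may depend on $R$.

The Christoffel symbols of metrics in $\mathcal G_{R+1}$ are bounded in $C^4$. By smooth dependence for ODEs and the inverse function theorem, there is $\ell>0$ with the following property. For each such metric, Fermi coordinates about any geodesic with $\gamma(0)=x$ form a chart on $\{|s|,\rho\le2\ell\}$, and normal coordinates at $x$ form a chart on $\{\rho\le2\ell\}$. These charts and their inverses are uniformly bounded in $C^3$, and $\Theta^{\pm1}$ is uniformly bounded in $C^2$.

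Choose $r_1>0$, and then $0<r<\ell/16$, so that in all these charts
$$\{\ell/4\le\rho\le\ell\}\cap B(x,2r_1)=\emptyset,\qquad\{|s|\le r,\ \rho\le2r\}\subset B(x,r_1).\tag{4.1}$$
Conditions on $s$ are omitted when $d=2$.

Fix $b_0\in C_c^\infty((-r,r))$ equal to $1$ on $[-r/2,r/2]$, and put $b_\nu(s)=b_0(s)e^{i\pi\nu s/r}$ for $\nu\in\mathbb Z$. For a $g_0$-unit vector $v\in T_xM$, let $\gamma_v^g$ be the unit-speed $g$-geodesic starting in the direction $v$.

Write $m=m(\lambda)=2^k$ and $\eta=m^{-1/8}$. A *test* is one of the functionals
$$P^g(u)=\int b_\nu(s)u(\gamma_v^g(s))\,ds\quad(|\nu|\le m),\qquad P^g(u)=2\lambda^{-1/2}u(x),$$
with deterministic $x,v,\nu$.

**Proposition 6.** *There is $C_R$ such that, for all large $\lambda$ and every test, the random metric of Theorem 1 satisfies*
$$\mathbb P\Big(g\in\mathcal G_R\ \text{ and }\ \sup_{u\ne0}\frac{|P^g(u)|}{\|u\|_{\lambda,\eta}}>C_R\eta^{1/2}\Big)\le\exp(-m^{1/9}).$$

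The supremum is lower semicontinuous in $g$, so the event is measurable.

*Proof.* **Step 1: splitting off a small noise.** Let $I$ be the set of $j$ for which $\operatorname{supp}\psi_{kj}$ misses $B(x,r_1)$. Put $\kappa=\sqrt m\log m/(\lambda a_k)$. Since $m\le\lambda a_k$, we have $\kappa\le1$. We may therefore realize the Gaussians as
$$\xi_{kj}=\sqrt{1-\kappa^2}\,\xi_j'+\kappa\zeta_j\qquad(j\in I),$$
where the $\xi'_j$ and $\zeta_j$ are new independent standard Gaussians. Then
$$g=e^{2V_\zeta/\lambda}g',\qquad V_\zeta=\sqrt m\log m\sum_{j\in I}\zeta_j\psi_{kj},$$
and the metric $g'$ is independent of $\zeta$.

Outside an event of probability at most $Cm^2e^{-m^2/2}$, we have $\max_j|\zeta_j|\le m$, and hence
$$\|V_\zeta\|_{C^l}\le Cm^{l+3/2}\log m\qquad(0\le l\le5).\tag{4.2}$$
By (1.2), if (4.2) holds and $g\in\mathcal G_R$, then $g'\in\mathcal G_{R+1}$ for large $\lambda$.

We therefore condition on $g'$ and assume $g'\in\mathcal G_{R+1}$. The vector $\zeta$ is still standard Gaussian. Coordinates and inner products now refer to $g'$. Since $g=g'$ on $B(x,r_1)$, (4.1) gives $P^g=P^{g'}$. We call this functional $P$.

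Define
$$H_\zeta=-\frac{\Delta_{g'}+\lambda^2}{2\lambda}-V_\zeta,\qquad G_\zeta=(H_\zeta-i\eta)^{-1}.$$
The operator $H_\zeta$ is real and self-adjoint, with domain $H^2(M)$.

Choose smooth cutoffs $\chi_1(\rho)$ and $\chi_2(\rho)$ that decrease from $1$ to $0$ on $[r,2r]$ and $[\ell/2,\ell]$ respectively, and are constant elsewhere. Let $a=b_\nu(s)$ if $d=1$, and $a=1$ if $d=2$. Set
$$W=a\Theta^{-1/2}\Phi,\qquad\theta_\zeta(z,\rho)=\int_0^\rho V_\zeta(z,\rho')\,d\rho',$$
$$F=\chi_1'W,\qquad F_\zeta=\chi_2'e^{i\theta_\zeta}W,\qquad X(\zeta)=\langle G_\zeta F_\zeta,F\rangle.$$
The inner product is linear in its first argument. By (2.1), $\|F\|$ and $\|F_\zeta\|$ are $O(1)$. By (4.1), $V_\zeta$ and $\theta_\zeta$ vanish on the support of $\chi_1W$.

**Step 2: reduction to $X$.** We claim that, when (4.2) holds,
$$|P(u)|\le C\eta^{1/2}(1+|X(\zeta)|)^{1/2}\|u\|_{\lambda,\eta}.\tag{4.3}$$
Here $\|u\|_{\lambda,\eta}$ is computed with $g$. Normalize it to be $1$. On a surface $\Delta_{g'}=e^{2V_\zeta/\lambda}\Delta_g$, so
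$$-2\lambda H_\zeta u=e^{2V_\zeta/\lambda}(\Delta_g+\lambda^2)u-\lambda^2\big(e^{2V_\zeta/\lambda}-1-2V_\zeta/\lambda\big)u.$$
Thus $\|H_\zeta u\|\le C(\eta+m^4/\lambda)\le C\eta$.

Apply Lemma 4 with $A=\chi_1a$. Since $V_\zeta=0$ on its support and $\|A\|_{C^2}\le Cm^2$,
$$|P(u)|\le|\langle F,\bar u\rangle|+C\eta.$$
Using $\eta\|G_\zeta F\|^2=\operatorname{Im}\langle G_\zeta F,F\rangle$, we obtain
$$|\langle F,\bar u\rangle|=|\langle G_\zeta F,(H_\zeta+i\eta)\bar u\rangle|\le C\eta\|G_\zeta F\|\le C\eta^{1/2}|\langle G_\zeta F,F\rangle|^{1/2}.\tag{4.4}$$

Next take $A=(\chi_2-\chi_1)ae^{i\theta_\zeta}$ and $w=\Theta^{-1/2}A\Phi$. This $A$ vanishes near $\Sigma$, and (4.2) gives $\|A\|_{C^2}\le Cm^6$. By Lemma 4, (2.1) and (1.2),
$$iH_\zeta w=\Theta^{-1/2}\Phi\,(\partial_\rho A-iV_\zeta A)+O_{L^2}(m^6/\lambda)=F_\zeta-F+O_{L^2}(\eta).$$
We have $\|w\|\le C$, $\|G_\zeta H_\zeta\|\le1$ and $\|G_\zeta\|\le\eta^{-1}$. It follows that
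$$\langle G_\zeta F,F\rangle=X(\zeta)+O(1).$$
Together with (4.4), this proves (4.3).

**Step 3: decomposition into beams.** Steps 3 and 4 do not use (4.2), and their bounds hold for every $\zeta\in\mathbb R^I$.

Divide the set of normals, $[-r,r]\times\{\pm\}$ or $S^1$, into $m$ equal intervals $Z_n$. Put
$$S_n=\{z\in Z_n,\ \ell/4\le\rho\le\ell/2\},\qquad I_n=\{j:\operatorname{supp}\psi_{kj}\cap S_n\ne\emptyset\}.$$
For large $m$, (4.1) gives $I_n\subset I$. Each $S_n$ is a strip of length comparable to $1$ and width comparable to $1/m$. Therefore $cm\le\#I_n\le Cm$, and each $j$ lies in $O(1)$ of the sets $I_n$.

Let $d_n=\mathbf 1_{I_n}/\sqrt{\#I_n}$, $V_n=V_{d_n}$ and $\theta_n=\theta_{d_n}$. Since $\sum_{j\in I_n}\psi_{kj}=1$ on $S_n$,
$$V_n\ge0,\qquad\theta_n\ge0,\qquad\sum_nV_n\le C\log m,\qquad\sum_n\theta_n\le C\log m,\tag{4.5}$$
$$\theta_n\ge c\log m\quad\text{on }\{z\in Z_n,\ \rho\ge\ell/2\}.\tag{4.6}$$
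Write $X=\sum_nX_n$, where
$$X_n(\zeta)=\langle G_\zeta\mathbf 1_{Z_n}F_\zeta,F\rangle.$$
Since $\|\mathbf 1_{Z_n}F_\zeta\|\le Cm^{-1/2}$, we have $|X_n|\le\alpha:=C\eta^{-1}m^{-1/2}$.

**Step 4: concentration.** We check the other two hypotheses of Lemma 5. By the resolvent identity,
$$\partial_{d_n}X=\langle V_nG_\zeta F_\zeta,G_\zeta^*F\rangle+i\langle\theta_nF_\zeta,G_\zeta^*F\rangle.$$
Take absolute values inside the integrals and sum, using (4.5):
$$\sum_n|\partial_{d_n}X|\le C\log m\,\big(\|G_\zeta F_\zeta\|+\|F_\zeta\|\big)\|G_\zeta^*F\|\le\beta:=C\eta^{-2}\log m.$$

Now fix $n$ and a real vector $\zeta^\perp\perp d_n$. For $\operatorname{Im}t\ge0$, the operator
$$H_{\zeta^\perp}-tV_n-i\eta$$
is a bounded perturbation of a self-adjoint operator. Its imaginary part is at most $-\eta$, because $V_n\ge0$. So it is invertible, and its inverse is holomorphic in $t$ with norm at most $\eta^{-1}$. Also $F_{\zeta^\perp+td_n}=e^{it\theta_n}F_{\zeta^\perp}$. By (4.6), $X_n$ extends holomorphically to the closed upper half-plane, with
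$$|X_n(\zeta^\perp+td_n)|\le\alpha\exp(-c\log m\cdot\operatorname{Im}t).$$
In the Gaussian integral defining $\mathbb E_nX_n$, shift the contour to $\operatorname{Im}t=c\log m$. This gives
$$|\mathbb E_nX_n|\le\alpha\exp(-\tfrac12c^2\log^2m).$$
Hence $\sum_n|\mathbb E_nX_n|\le1$ for large $m$.

Since $\alpha\beta\le Cm^{-1/8}\log m$, Lemma 5 yields
$$\mathbb P(|X|\ge3\mid g')\le4\exp(-cm^{1/8}/\log m).$$
Add the probability that (4.2) fails, and apply (4.3). ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Almost surely $g\in\mathcal G_R$ for some integer $R$, so we may fix $R$.

First let $\lambda=\sqrt N$ with $N\in\mathbb N$. Take $(x,v)$ in a $\lambda^{-6}$-net of the unit tangent bundle of $g_0$. This gives $O(\lambda^{19})$ tests. By hypothesis,
$$\exp(-m^{1/9})\le\exp(-(\log\lambda)^{10/9}).$$
Proposition 6 and the Borel–Cantelli lemma now show that, almost surely on $\{g\in\mathcal G_R\}$, for all large $N$ all these tests satisfy
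$$|P^g(u)|\le C\eta^{1/2}\|u\|_{\lambda,\eta}.\tag{5.1}$$

By elliptic regularity and Sobolev embedding,
$$\|u\|_{C^{1/2}}\le C\|u\|_{H^2}\le C\lambda^2\|u\|_{\lambda,\eta}.$$
Geodesic segments are Lipschitz functions of their initial data. Moving $(x,v)$ to a nearest net point therefore changes $P^g(u)$ by $O(\lambda^{-1})\|u\|_{\lambda,\eta}$. So (5.1) holds for all tests, which includes the sup-norm bound.

Suppose $b$ is supported in $(-r/2,r/2)$. Its Fourier series on $[-r,r]$ gives
$$b=\sum_\nu c_\nu b_\nu,\qquad|c_\nu|\le C\|b\|_{C^4}(1+|\nu|)^{-4}.$$
For $|\nu|\le m$ use (5.1). For $|\nu|>m$, Lemma 4 for the metric $g$, with $A=\chi_1b_\nu$, gives
$$\Big|\int b_\nu(s)u(\gamma(s))\,ds\Big|\le C\nu^2\|u\|_{\lambda,\eta}.$$
These terms contribute at most $Cm^{-1}\|b\|_{C^4}\|u\|_{\lambda,\eta}$ in total. A partition of unity handles general $b$.

Finally, for arbitrary large $\lambda$ choose $N$ with $0\le\lambda^2-N<1$. Then $\eta(\lambda)$ and $\eta(\sqrt N)$ are comparable. So are the two quasimode norms, since $\lambda\eta\ge1$. ∎

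*Proof of Corollary 2.* In (a), $m(\lambda)$ is comparable to $\lambda^{1/(q+2)}$, so $\eta^{1/2}\le C\lambda^{-\delta}$. For a closed geodesic, take $\int b=1$ and use
$$\int_\gamma u\,ds=\int_0^{|\gamma|}\!\int b(s)u(\gamma(t+s))\,ds\,dt.$$

In (b) we may enlarge $\varepsilon$, and so assume it is nonincreasing and at least $(\log\lambda)^{-1/2}$. Put
$$\sigma_k=6+\varepsilon(2^k)^{-1/2},\qquad a_k=2^{-k\sigma_k}.$$
Since $\sigma_k\to\infty$, the field $\phi$ is almost surely smooth. For large $\lambda$ let $k=\lceil16\varepsilon(\lambda)\log_2\lambda\rceil$. Then $2^k\le\lambda$, and hence
$$k(\sigma_k+1)\le17\varepsilon(\lambda)\big(7+\varepsilon(\lambda)^{-1/2}\big)\log_2\lambda=o(\log\lambda).$$
Thus $2^k\le\lambda a_k$, so $m(\lambda)\ge\lambda^{16\varepsilon(\lambda)}\ge(\log\lambda)^{10}$. Theorem 1 applies, with $\eta^{1/2}\le\lambda^{-\varepsilon(\lambda)}$.

Both arguments also apply to $ta_k$ for fixed $0<t\le1$. Letting $t\to0$ along a sequence proves density, since $g_0$ is an arbitrary smooth metric. ∎

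## 6. Proof of Theorem 3

Fix an integer $N>1/\epsilon$. Put
$$T=c\log\lambda,\qquad h=\lambda^{-1/(5(N+2))}.$$
We take $c=c(g,N)\le1$ so small that each factor $e^{CT}$ below is at most a sufficiently small power of $\lambda$. Only finitely many such factors occur.

Lift $\gamma$ to the universal cover, with deck group $\Gamma$, and let $o=\gamma(0)$. Since $K\le0$, the Fermi coordinates $(s,y)\in\mathbb R^2$ about $\gamma$ are global. The metric is $dy^2+\Theta^2ds^2$, where
$$\partial_y^2\Theta=|K|\Theta,\qquad\Theta(s,0)=1,\qquad\partial_y\Theta(s,0)=0.\tag{6.1}$$
Thus $\Theta\ge1$, and the functions $s$ and $y$ are $1$-Lipschitz. Derivatives of the geodesic flow grow at most exponentially. Hence on $\{|y|\le T\}$ the first two covariant derivatives of $s$, $y$ and $\Theta^{-1/2}$ are $O(e^{CT})$.

Write $\sigma_s$ for the geodesic $y\mapsto(s,y)$. For compactly supported $v$, let $\Pi v=\sum_{\alpha\in\Gamma}v\circ\alpha$, regarded as a function on $M$.

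**Lemma 7.** *Let $q\in C_c^1((0,T))$ with $\|q\|_{C^1}\le1$, and let $v=q(y)b(s)\Theta^{-1/2}e^{i\lambda y}$. Then*
$$\|\Pi v\|^2\le CT\big(1+T^{1+2/N-1/p}\big).$$

*Proof.* **Step 1: removing nonstationary points.** We have
$$\|\Pi v\|^2=\sum_\alpha\int v\,\overline{v\circ\alpha}\,dV.$$
Put $S=\{|s|\le\frac12,\ 0\le y\le T\}$. Only $O(e^{CT})$ elements have $S\cap\alpha^{-1}S\neq\emptyset$. Let
$$\Psi_\alpha=y-y\circ\alpha,\qquad\Omega_\alpha=S\cap\alpha^{-1}S\cap\{|\nabla\Psi_\alpha|\le\lambda^{-1/4}\},\qquad E_\alpha=s(\Omega_\alpha).$$
In each integral, insert a smooth cutoff in the variable $\lambda^{1/2}|\nabla\Psi_\alpha|^2$. On the part where $|\nabla\Psi_\alpha|\ge\frac12\lambda^{-1/4}$, integrate by parts once along $\nabla\Psi_\alpha/|\nabla\Psi_\alpha|^2$. This gives
$$\Big|\int v\,\overline{v\circ\alpha}\Big|\le\frac12\int_{\Omega_\alpha}\big(|v|^2+|v\circ\alpha|^2\big)+O(e^{CT}\lambda^{-1/2}).$$
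Since $\alpha\Omega_\alpha=\Omega_{\alpha^{-1}}$ and $|v|^2dV\le C\,ds\,dy$,
$$\|\Pi v\|^2\le CT\sum_\alpha|E_\alpha|+1.\tag{6.2}$$

**Step 2: each $E_\alpha$ is short.** Write $o_\alpha=\alpha^{-1}o$. The $O(1)$ elements with $d(o,o_\alpha)\le L+10$ contribute $O(1)$ to the sum. Consider any other $\alpha$ with $|E_\alpha|>0$. Let $[s_\alpha-w_\alpha,s_\alpha+w_\alpha]$ be the convex hull of the compact set $E_\alpha$.

From a point of $\Omega_\alpha$, the geodesic in the direction $-\nabla(y\circ\alpha)$ meets $\alpha^{-1}\gamma$ orthogonally. It does so within time $T$, at distance at most $\frac12$ from $o_\alpha$. The geodesic in the direction $-\nabla y$ stays $O(e^{CT}\lambda^{-1/4})$-close to it in the unit tangent bundle. Hence, for $s\in E_\alpha$, the geodesic $\sigma_s$ crosses $\alpha^{-1}\gamma$ within distance $1$ of $o_\alpha$, at an angle within $\lambda^{-1/5}$ of $\pi/2$.

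Apply this to the two endpoints $s_\alpha\pm w_\alpha$. Let $t_\alpha$ be the $y$-coordinate of one of the crossing points, so that $L+8\le|t_\alpha|\le T+1$. Assume $t_\alpha>0$; the other case is symmetric.

Distinct geodesics meet at most once. So the segment of $\alpha^{-1}\gamma$ between the crossing points is a graph over $|s-s_\alpha|\le w_\alpha$. It lies within distance $1$ of $o_\alpha$, and $|y-t_\alpha|\le2$ on it. Together with $\gamma$ and $\sigma_{s_\alpha\pm w_\alpha}$, it bounds a geodesic quadrilateral
$$Q_\alpha\supset\{|s-s_\alpha|\le w_\alpha,\ 0\le y\le t_\alpha-2\}.$$
By Gauss–Bonnet,
$$\int_{Q_\alpha}|K|\,dV\le2\lambda^{-1/5}=2h^{N+2}.\tag{6.3}$$
Since $Q_\alpha$ contains $N_{w_\alpha}(\sigma_{s_\alpha}([1,L+1]))$, condition $(H_p)$ gives
$$|E_\alpha|\le2w_\alpha\le CT^{-1/p}.\tag{6.4}$$

**Step 3: few quadrilaterals are wide.** The elements with $w_\alpha<h$ contribute $O(e^{CT}h)=O(1)$ to the sum in (6.2). Call the others *wide*. We show that there are $O(T^{1+2/N})$ of them.

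Let $\alpha$ be wide and $h\le y\le t_\alpha-3$. The ball of radius $h$ about $\sigma_{s_\alpha}(y)$ lies in $Q_\alpha$. In normal coordinates at its centre, let $\mathcal T$ be the Taylor polynomial of $K$ of degree $N-1$. By (6.3) and Taylor's theorem, the mean of $|\mathcal T|$ on this ball is $O(h^N)$.

By scaling and the equivalence of norms on polynomials, the coefficients of $\mathcal T$ of degree $j$ are $O(h^{N-j})$. So $|K|\le CD^N$ on the concentric ball of radius $2D$, for every $h\le D\le1$. Taking $D=c'T^{-2/N}$ with $c'$ small, we obtain
$$|K|\le T^{-2}\quad\text{on }N_D\big(\sigma_{s_\alpha}([0,t_\alpha-3])\big).\tag{6.5}$$

Consider the rectangles $\{|s-s_\alpha|\le a,\ 0\le y\le t_\alpha-3\}$ for $0\le a\le D/4$. If $\Theta\le3$ on such a rectangle, then it lies in the neighbourhood in (6.5). On any such rectangle lying in that neighbourhood, (6.1) gives $\Theta\le\cosh1<2$. By continuity in $a$, starting from $a=0$, we get $\Theta<2$ on the rectangle with $a=D/4$.

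Now suppose $\alpha'$ is also wide, with $|s_{\alpha'}-s_\alpha|\le D/4$ and $|t_{\alpha'}-t_\alpha|\le1$. The points $(s_\alpha,t_\alpha-3)$ and $(s_{\alpha'},t_\alpha-3)$ are then within distance $1$ of each other. They lie within distance $7$ of $o_\alpha$ and $o_{\alpha'}$ respectively. Thus $d(o_\alpha,o_{\alpha'})\le15$, which leaves $O(1)$ choices of $\alpha'$.

All pairs $(s_\alpha,t_\alpha)$ lie in $[-\frac12,\frac12]\times[-T-1,T+1]$. Hence there are $O(T/D)=O(T^{1+2/N})$ wide elements. Together with (6.2) and (6.4), this proves the lemma. ∎

### The upper bound

Take $\chi\in C_c^\infty((-1,1))$ equal to $1$ near $0$. Apply Lemma 4 in the universal cover, to the lift of $u$, with $A=b(s)\chi(|y|/T)$. Let $w=\Theta^{-1/2}Ae^{i\lambda|y|}$, and define $\tilde w$ in the same way with $\chi'$ in place of $\chi$. If $\|u\|_{\lambda,1/\log\lambda}=1$, then
$$\Big|\int b(s)u(\gamma(s))\,ds\Big|\le T^{-1}\big(\|\Pi w\|+\|\Pi\tilde w\|\big)+O(e^{CT}/\lambda).$$

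Split each of $w$ and $\tilde w$ smoothly into three pieces. One is supported in $\{|y|\le2\}$, and its periodization has norm $O(1)$. The other two are bounded multiples of functions as in Lemma 7, one on each side of $\gamma$. The right side is therefore at most
$$C\big(T^{-1/2}+T^{1/N-1/(2p)}\big),$$
as required.

### Sharpness

Let $p>1$. Take a closed hyperbolic surface and a collar $dx^2+\cosh^2x\,dt^2$, $t\in\mathbb R/\ell\mathbb Z$, around a simple closed geodesic. Replace $\cosh x$ by a smooth even function $\omega$ such that

- $\omega(x)=1+\exp(-|x|^{-p})$ near $0$;
- $\omega(x)=\cosh x$ for $|x|\ge x_0$, where $x_0$ lies inside the collar;
- $\omega''(x)>0$ for $x\ne0$.

Such a function exists because the chord from $(0,1)$ to $(x_0,\cosh x_0)$ has slope strictly between $0$ and $\sinh x_0$.

In the collar $K=-\omega''/\omega$. So $K<0$ off the core $\{x=0\}$, and $|K|\ge c\exp(-|x|^{-p})$ near it. Every ball of radius $r\le1$ in the universal cover contains a ball of radius $cr$ lying at distance at least $cr$ from all lifts of the core. Hence $(H_p)$ holds.

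Take $0\le\psi\in C_c^\infty((-1,1))$ with $\psi\ne0$. For large $\lambda\in(2\pi/\ell)\mathbb N$ put
$$\varrho=(2\log\lambda)^{-1/p},\qquad u=\psi(x/\varrho)e^{i\lambda t}.$$
On the support of $u$ we have $0\le\omega-1\le\lambda^{-2}$. Therefore, pointwise,
$$(\Delta+\lambda^2)u=\Big(\partial_x^2+\frac{\omega'}{\omega}\partial_x+\lambda^2(1-\omega^{-2})\Big)u=O(\varrho^{-2}).$$
It follows that $\|u\|_{\lambda,1/\log\lambda}\le C\varrho^{1/2}$.

The curve $t=0$ is a geodesic. With $b=1$ near $x=0$, the period of $u$ over it is $\varrho\int\psi$. The ratio of the period to the norm is thus at least $c(\log\lambda)^{-1/(2p)}$. This completes the proof of Theorem 3. ∎
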